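\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}
\title[A Two-Point Hal\'asz Theorem]{A Two-Point Hal\'asz Theorem and Correlations of the Truncated M\"obius Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\omega_y(n)$ count the primes $p\le y$ dividing $n$, and put $\mu_y:=\mu^2(-1)^{\omega_y}$. We evaluate $\sum_{n\le x}\mu_y(n)\mu_y(n+a)$ with error $O(x(\log x)^{-1+\e})$ in the whole range $2\le y\le x$, and obtain a Selberg--Delange formula with the same error for the correlations of $\mu^2z^{\omega}$, $|z|\le1$. The main input is a comparison theorem for \emph{arbitrary} $1$-bounded multiplicative functions. It also gives
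\[
\frac1x\sum_{n\le x}f(n)g(n+a)\ll\Big(e^{-M(f)-M(g)}+\frac1{\log x}\Big)^{1-\e},
\]
where $M$ measures the distance to twisted Dirichlet characters. Apart from $\e$, both terms are best possible.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{On the Truncated Chowla Problem}
Fix $a\in\mathbb N$. Chowla predicted that $\mu(n)$ and $\mu(n+a)$ are uncorrelated. One can approach this by letting only the primes $p\le y$ change the sign, or by replacing the sign with a small rotation. Let $\omega_y(n)$ be the number of primes $p\le y$ dividing $n$, let $\mu_y:=\mu^2(-1)^{\omega_y}$, and let $\beta:=\log x/\log y$. Mangerel \cite[Theorem 1.2]{Man} showed, for $\beta$ not too large and for small $w:=\max\{|u|,|v|\}$, that
\begin{gather}
\frac1x\sum_{n\le x}\mu_y(n)\mu_y(n+a)\ll\frac1{\log\log y}+e^{-\frac1{21}\beta\log\beta},\label{MA}\\
\frac1x\sum_{n\le x}\mu^2(n)\mu^2(n+a)e^{iu\omega(n)+iv\omega(n+a)}\ll w\log(1/w)+(\log x)^{-\frac13(u^2+v^2)}.\label{MB}
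\end{gather}
These bounds tend to $0$ only when $\beta\to\infty$ and $w\to0$, respectively.

After work on logarithmic averages by Tao \cite{Tao}, Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pil}, OpenAI \cite{OA1} proved the binary Chowla conjecture, and the corrected binary Elliott conjecture without a rate. Lichtman \cite{Lic} obtained the saving $(\log x)^{-1+\e}$ for $\mu$, and Hughes \cite{Hug} obtained it for pairs of functions equal to $-1$ at all large primes. That hypothesis excludes the functions in \eqref{MA} and \eqref{MB}, whose correlations have main terms. We shall determine these main terms, with no restriction on $y$, $u$ or $v$.

For $1$-bounded multiplicative $f,g$ define the local factors
\[
\sigma_p(f,g):=\lim_{N\to\infty}\frac1N\sum_{n\le N}f(p^{v_p(n)})\,g(p^{v_p(n+a)}),\qquad\sigma_p(f):=\sigma_p(f,1).
\]
\begin{thm}\label{CHOW}
Fix $a\in\mathbb N$ and $\e>0$.

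a) Uniformly for $2\le y\le x$,
\[
\frac1x\sum_{n\le x}\mu_y(n)\mu_y(n+a)=\prod_p\sigma_p(\mu_y,\mu_y)+O\big((\log x)^{-1+\e}\big),
\]
and the product has absolute value $\asymp(\log y)^{-4}$.

b) Uniformly for $|z_1|,|z_2|\le1$, with $f_j:=\mu^2z_j^{\omega}$,
\[
\frac1x\sum_{n\le x}f_1(n)f_2(n+a)=\frac{(\log x)^{z_1+z_2-2}}{\Gamma(z_1)\Gamma(z_2)}\prod_p\sigma_p(f_1,f_2)\Big(1-\frac1p\Big)^{z_1+z_2-2}+O\big((\log x)^{-1+\e}\big).
\]

c) Uniformly for $|z_1|,|z_2|\le1$ and $2\le y_1,y_2\le\infty$, with $f_j:=\mu^2z_j^{\omega_{y_j}}$,
\[
\frac1x\sum_{n\le x}f_1(n)f_2(n+a)=\prod_p\frac{\sigma_p(f_1,f_2)}{\sigma_p(f_1)\sigma_p(f_2)}\prod_{j=1,2}\Big(\frac1x\sum_{n\le x}f_j(n)\Big)+O\big((\log x)^{-1+\e}\big).
\]
\end{thm}
In particular, the right side of \eqref{MB} may be replaced by $(\log x)^{\cos u+\cos v-2}+(\log x)^{-1+\e}$ for all real $u,v$, and b) is an asymptotic formula for all fixed $u,v$ with $\cos u+\cos v>1$.
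\begin{rem}
Daboussi and S\'ark\"ozy \cite{DaS} treated truncated functions by the sieve. Sieve error terms depend on $\beta$. They beat ours when $\beta\ge\log\log x$, but save only a constant when $\beta$ is fixed. Concerning b), Tao and Ter\"av\"ainen \cite{TT} save a small power of $\log x$ for such functions at almost all scales, and Wang and Yi \cite{WY} adapt the method of \cite{OA1} to general rotations. Walsh \cite{Wal} treats the related correlations of divisor functions.

One expects the sum in a) to be $O((\log y)^{-4})$ for all $y\le x$. We do not prove this. At $y=x$ we only recover Lichtman's bound.
\end{rem}

\subsection{A Two-Point Hal\'asz Theorem}
Our method needs no information on the values of the functions at primes, and in that generality the exponent $1$ is optimal. Put $\D(f,g;x)^2:=\sum_{p\le x}(1-\operatorname{Re}f(p)\ov{g(p)})/p$ and
\[
M(f):=\min\D(f,\chi(n)n^{it};x)^2,
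\]
where $\chi$ runs over primitive characters of conductor at most $(\log x)^{25}$ and $|t|\le x(\log x)^{300}$.
\begin{thm}\label{HAL}
Fix $a\in\mathbb N$ and $0<\e<1$. Uniformly over $1$-bounded multiplicative $f$ and $g$,
\[
\frac1x\sum_{n\le x}f(n)g(n+a)\ll e^{-(1-\e)(M(f)+M(g))}+(\log x)^{-1+\e}.
\]
The factor $1-\e$ in the first term cannot be replaced by a constant exceeding $1$. If $\e<1/2$, the second term cannot be replaced by $o(1/\log x)$.
\end{thm}
Hughes \cite[Theorem 1 and Proposition 4]{Hug} placed the supremum over $g$ of $|\sum_{n\le x}\mu(n)g(n+a)|$ between $x/\log x$ and $x(\log x)^{-1/2+\e}$. We show that the lower bound has the correct exponent.
\begin{thm}\label{ARB}
Fix $a\in\mathbb N$ and $\e>0$. Uniformly for $y\ge x^{1/(\log\log x)^3}$ and $1$-bounded multiplicative $g$,
\[
\sum_{n\le x}\mu_y(n)g(n+a)\ll x(\log x)^{-1+\e}.
\]
\end{thm}
\begin{rem}
Section 3 is a version of the determinant graph method of OpenAI \cite{OA2}, as developed by L\"u, Wang and Wu (see \cite{Lic}), Lichtman and Hughes. The auxiliary primes, the good states and the separation of fresh from returning primes come from those works. The bands and the exact Ramar\'e decomposition come from \cite{Lic,Hug}.

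In \cite{Lic,Hug} the second function is opened with Vaughan's identity, which is unavailable for an arbitrary function. We extract a single small prime from it instead, and obtain independence by averaging over shears. We also subtract a projection onto the major arcs, which retains the main terms. No result of these preprints is assumed.
\end{rem}

\subsection{Notation and Conventions}
We take $x$ large and $0<\e<1/10$. Implied constants may depend on $a$ and $\e$, and are ineffective. Put
\[
L:=\log x,\qquad\LL:=\log L,\qquad Q:=L^{25},\qquad Z:=x^{1/\LL^3}.
\]
Throughout, $x/L\le X\le x$, $I:=(X,2X]$ and $h=\pm a$. We write $U^hG(n):=G(n+h)$ and $\la F,G\ra:=\sum_nF(n)\ov{G(n)}$. For a set of primes $\mc Q$ let $V(\mc Q):=\prod_{p\in\mc Q}(1-1/p)$. An integer is \emph{$y$-rough} if it has no prime factor $\le y$. The letter $\rho$ runs over the fractions modulo $1$ of denominator at most $Q$, and $\chi$ over the primitive characters of conductor at most $Q$. Put
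\[
\mf c(n):=\sum_\rho e(\rho n),\quad\hat u(\rho,t):=\sum_n\frac{u(n)e(-\rho n)}{n^{1/2+it}},\quad\hat u(\chi,t):=\sum_n\frac{u(n)\ov\chi(n)}{n^{1/2+it}}.
\]

We use freely the large sieve, the mean value theorem for Dirichlet polynomials, Gallagher's lemma, the upper bound sieve and the fundamental lemma, and the following standard facts (see \cite{IK,Ten}).

(i) (Euler summation and van der Corput's estimates.) There is an absolute $\delta\in(0,10^{-3})$ such that, for $x^{1/10}\le N\le x^2$, intervals $I'\subset[N,2N]$, $|t|\le x^3$ and $d\le x^{100\delta}$,
\begin{equation}\label{E}
\sum_{n\in I',\ n\equiv n_0\,(d)}n^{it}=\frac1d\int_{I'}\xi^{it}d\xi+O(Nx^{-100\delta}).
\end{equation}

(ii) (Vinogradov--Korobov and Siegel--Walfisz.) For characters $\chi'$ of modulus at most $Q^2$, $|t|\le x^3$, $\exp(L^{7/10})\le P\le x^2$ and intervals $I'\subset[P,2P]$,
\begin{equation}\label{VK}
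\sum_{n\in I'}\Lambda(n)\chi'(n)n^{it}=1_{\chi'\text{ principal}}\int_{I'}\xi^{it}d\xi+O_A(PL^{-A}).
\end{equation}

(iii) (Hal\'asz.) For $1$-bounded multiplicative $f$ and $M':=\min_{|t|\le L^2}\D(f,n^{it};x)^2$,
\begin{equation}\label{H}
\frac1X\sum_{n\le X}f(n)\ll(1+M')e^{-M'}+\LL/L.
\end{equation}

(iv) (Kubilius' model.) If $f,g$ are $1$-bounded, multiplicative and equal to $1$ on $Z$-rough integers, then
\begin{equation}\label{K}
\frac1x\sum_{n\le x}f(n)g(n+a)=\prod_p\sigma_p(f,g)+O(L^{-2}).
\end{equation}

(v) (Rankin.) For $y\ge10$, the sum of $1/s$ over $y$-smooth $s>y^u$ is $O(e^{-u}\log y)$.

\section{A Projection onto the Major Arcs}
Call $\mc T\subset[-x^2,x^2]$ \emph{thin} if it has measure at most $x^{2\delta}$. We begin with an inequality of Hal\'asz--Montgomery type.
\begin{lem}\label{HM}
Let $\mc T$ be thin and let $I'\subset[x^{1/10},x^2]$ be an interval.

a) Let $P(n)=\sum_\rho\int_{\mc T}c(\rho,t)e(\rho n)n^{-1/2+it}dt$. There is $0\le E\le2\pi\|c\|_2^2$ such that, for all $Q$-rough $d\le x^{10\delta}$ and all $n_0$,
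\[
\sum_{n\in I',\ n\equiv n_0\,(d)}|P(n)|^2=E/d+O(x^{-90\delta}\|c\|_2^2).
\]

b) Let $\mc Q$ be a set of primes in $(Q,x^\delta]$, possibly empty, and let $u$ be supported on integers of $I'$ with no prime factor in $\mc Q$. Then
\[
\sum_\chi\int_{\mc T}|\hat u(\chi,t)|^2dt\le\sum_\rho\int_{\mc T}|\hat u(\rho,t)|^2dt\ll V(\mc Q)\|u\|_2^2.
\]
\end{lem}
\begin{proof}
For a), expand the square, split $n$ into classes modulo the denominator of $\rho-\rho'$, and apply \eqref{E}. The main terms with $\rho\ne\rho'$ cancel, and $\|c\|_1^2\le Q^2x^{2\delta}\|c\|_2^2$. We obtain $E=\sum_\rho\int_{I'}|\int_{\mc T}c(\rho,t)\xi^{it}dt|^2d\xi/\xi$, which Plancherel's theorem bounds.

By a), an upper bound sieve of level $x^{10\delta}$ shows that the sum of $|P|^2$ over the sifted integers is $\ll V(\mc Q)\|c\|_2^2$. The second inequality in b) is the dual of this. The first follows from Gauss sums.
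\end{proof}
Let $\mc T_0\subset[-xQ^{10},xQ^{10}]$ be a set covered by $\exp(L^{1-\e/2})$ unit intervals. It will be chosen in Section 4. Convolve the indicator of its $2x^\delta$-neighbourhood with a smooth probability density scaled to $[-x^\delta,x^\delta]$, and call the result $\varpi$. Then $0\le\varpi\le1$, and $\varpi=1$ within distance $x^\delta$ of $\mc T_0$. From now on $\mc T$ is the support of $\varpi$, which has measure at most $x^{\delta+o(1)}$. For functions on $[1,x^2]$ define
\[
\Pi F(n):=\frac1{2\pi}\sum_\rho\int\varpi(t)\hat F(\rho,t)e(\rho n)n^{-1/2+it}dt=\sum_{n'}F(n')\,\mf c(n-n')\frac{\check\varpi(\log(n/n'))}{\sqrt{nn'}},
\]
where $\check\varpi(v):=\frac1{2\pi}\int\varpi(t)e^{itv}dt$. Integration by parts gives
\begin{equation}\label{DECAY}
|\check\varpi(v)|+x^{-1}|\check\varpi'(v)|\ll_jx^{\delta+o(1)}(1+x^\delta|v|)^{-j}.
\end{equation}
So at negligible cost we may, and shall, treat $\Pi F$ as supported within a factor $2$ of the support of $F$. The operator $\Pi$ is self-adjoint and non-negative. For $F$ supported on $n\asymp X$ put
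\[
\|F\|_*^2:=\frac1X\la F,\Pi F\ra=\frac1{2\pi X}\sum_\rho\int\varpi(t)|\hat F(\rho,t)|^2dt.
\]
By Lemma \ref{HM}, $\|F\|_*\ll X^{-1/2}\|F\|_2$.
\begin{lem}\label{PI}
a) Let $F,G$ be supported on $n\asymp X$ and bounded by $x^{o(1)}$. Then $\Pi U^hG-U^h\Pi G\ll x^{-\delta/2}$ pointwise, and
\[
|\la F,U^h\Pi G\ra|\le X\big(\|F\|_*\|G\|_*+x^{-\delta/5}\big).
\]

b) Let $W\in C_c^\infty(0,\infty)$ be fixed, $t\in\mc T_0$, and $\mathbf e(n):=W(n/X)e(\rho n)n^{-1/2+it}$. Then $\Pi\mathbf e=\mathbf e+O(X^{-1/2}x^{-\delta})$.
\end{lem}
\begin{proof}
Shifting both $n$ and $n'$ by $h$ changes $v=\log(n/n')$ by $O(|v|/X)$. By \eqref{DECAY}, the change in the kernel, summed over $n'$, is $O(x^{-\delta+o(1)})$. This gives the first claim, and hence $\|U^hG\|_*^2=\|G\|_*^2+O(x^{-\delta/2+o(1)})$. Cauchy--Schwarz for the form $\la\cdot,\Pi\,\cdot\ra$ completes a).

By \eqref{E}, $\hat{\mathbf e}(\rho',t')=1_{\rho'=\rho}\int W(\xi/X)\xi^{-1+i(t-t')}d\xi+O(x^{-90\delta})$ for $t'\in\mc T$. The integral decays rapidly in $|t-t'|$, and $\varpi(t')=1$ for $|t-t'|\le x^\delta$. Mellin inversion gives b).
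\end{proof}

\section{A Determinant Equation with Two Short Variables}
Put $C_0:=100^{1/\e}$ and $\lambda_i:=(100C_0)^{i-1}L^\e$. For $\lambda_i\le L^{1-\e}$, the $i$th \emph{band} is the set of primes in $(e^{\lambda_i},e^{C_0\lambda_i}]$. It is \emph{low} if $\lambda_i\le L^{1/2-\e}$. There are $O(\LL)$ bands, each has $\sum1/p\asymp1$, and all their primes exceed $P_0:=\exp(L^\e)$. By Mertens' theorem,
\begin{equation}\label{DENS}
V(\text{all bands})\ll L^{-1+3\e},\qquad V(\text{low bands})\ll L^{-1/2+3\e}.
\end{equation}
A product of primes from distinct bands preceding the $i$th is at most $e^{\lambda_i/50}$. Set
\[
r:=\lceil250/\e\rceil,\qquad J:=\lfloor L^{\e/2}\rfloor,\qquad R:=\lceil L^{1/2}\rceil,\qquad\Delta:=(J+1)^r\ge Q^5.
\]

Fix $r$ low bands $\mc B_1,\dots,\mc B_r$, with lower endpoints $P_1<\dots<P_r$. Let $\mc S_j$ be the set of products of $j$ distinct primes from each $\mc B_i$. Let $\alpha$ be $1$-bounded and supported on $\mc S_1\cap(K,2K]$. Let $\psi$ be $1$-bounded and supported on the primes of $(B,2B]$ that lie in a band later than $\mc B_r$. We may assume that both are non-zero. Then $P_0\ll K\ll B^{1/50}$, $\log K\ll L^{1/2-\e}$ and $B=x^{o(1)}$.

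With $Y:=\lfloor K/Q^2\rfloor$, put
\[
\kappa_0(t):=\mf c(t)Y^{-1}(1-|t|/Y)_+,\qquad\kappa(t):=1_{t=0}-\kappa_0(t).
\]
Thus $\kappa$ is real and even, $|\kappa|\le1$, and $\sum_t|\kappa(t)|\ll Q^2$.
\begin{prop}\label{MINOR}
Suppose $|\gamma_c|^2\le\nu(c)$, where $\nu$ has finite support and, for some $N\ll X/B$,
\begin{equation}\label{NU}
\sum_{c\equiv c_0\,(d)}\nu(c)=N/d+O(x^{1-\delta})
\end{equation}
for all $Q$-rough $d\le x^\delta$ and all $c_0$. Then
\[
\Sigma:=\sum_{(k,k')=1}\ \sum_{b,b',c,c'}\alpha_k\ov{\alpha_{k'}}\psi_b\ov{\psi_{b'}}\gamma_c\ov{\gamma_{c'}}\,\kappa\big(kbc-k'b'c'-h(k-k')\big)\ll\frac{XK}Q.
\]
\end{prop}

A \emph{position} is a vector $v\in\mathbb Z^2$ with $v_2\in(B,2B]$ prime and $v_2\nmid v_1$. It is determined by $\xi_v:=v_1/v_2$, which has a residue modulo each prime of each $\mc B_i$. Let $\ov{v_1}$ be the inverse of $v_1$ modulo $v_2$, and put
\[
\theta_v:=\ov{v_1}/v_2\bmod1,\qquad[v,v']:=v_1v_2'-v_2v_1'=v_2v_2'(\xi_v-\xi_{v'}).
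\]
We have
\begin{equation}\label{DET}
v_2'\equiv\ov{v_1}[v,v']\pmod{v_2},
\end{equation}
so $v$ and $[v,v']$ determine the position $v'$.

A \emph{state} is a pair $s=(v,S)$ with $v$ a position and $S\in\mc S_{J+1}$. Let $\mc D(S)$ be the set of the $\Delta$ divisors of $S$ in $\mc S_J$. Let $\mc L_i$ be the set of products of one prime from each $\mc B_j$ with $j<i$, and define $\mc U_i$ likewise with $j>i$. Note that $|\mc L_i|\le P_i^{1/50}$.
\begin{defn}
Call $u\in\mc U_i$ \emph{exceptional} for $(v,S)$ if $\|hu(D\ell-\tilde D\tilde\ell)\theta_v\|\le1/P_i$ for some $D,\tilde D\in\mc D(S)$ and $\ell,\tilde\ell\in\mc L_i$ with $D\ell\ne\tilde D\tilde\ell$. The state is \emph{good} if:

(G1) $\|nD\theta_v\|>K^{-1/2}$ for all $D\in\mc D(S)$ and $1\le n\le Q$;

(G2) for each $i\le r$, the sum of $1/u$ over exceptional $u\in\mc U_i$ is at most $P_i^{-1/2}$.
\end{defn}
\begin{lem}\label{GOOD}
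For fixed $S$ and $v_2$, all but a proportion $O(P_0^{-1/4})$ of the non-zero classes $v_1\bmod v_2$ give good states.
\end{lem}
\begin{proof}
If $v_2\nmid n$, then $\|n\theta_v\|\le\eta$ for a proportion at most $4\eta$ of the classes. So (G1) fails for a proportion $O(\Delta QK^{-1/2})$.

Write $D=S/k$ and $\tilde D=S/\tilde k$. Then $k\tilde k(D\ell-\tilde D\tilde\ell)=S(\tilde k\ell-k\tilde\ell)$ with $0<|\tilde k\ell-k\tilde\ell|<B$, so $v_2\nmid hu(D\ell-\tilde D\tilde\ell)$. The sum in (G2) therefore has mean $O(\Delta^2P_i^{1/25-1})$, and Markov's inequality applies.
\end{proof}
Let $s=(v,Dk)$ and $s'=(v',Dk')$ be good states with $D\in\mc S_J$, $(k,k')=1$ and $D\mid[v,v']$. We set
\[
\mathsf A(s,s'):=\frac{\sqrt{kk'}}{2K\Delta}\,\alpha_k\ov{\alpha_{k'}}\,\kappa\Big(\frac{[v,v']}D-h(k-k')\Big),
\]
and $\mathsf A(s,s'):=0$ for all other pairs. This matrix is Hermitian. It is invariant under the shear $v\mapsto(v_1+v_2,v_2)$, which sends $\xi_v$ to $\xi_v+1$. On its support, $|[v,v']|\le DK_1$, where $K_1:=(a+1)K$.

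A \emph{memory} $\mf m$ at $(v,S)$ is a set of at most $2rR$ primes of $\bigcup\mc B_i$ not dividing $S$, each with a residue $\mf m(p)$ modulo $p$. Define a matrix $\mathsf M$ on pairs $(s,\mf m)$ as follows. A transition from $(s,\mf m)$ to $(s',\mf m')$ has weight $\mathsf A(s,s')$ times one factor for each $p\mid kk'$.
\begin{itemize}
\item A prime $p\mid k$ is either \emph{dropped}, with factor $p^{-1/2}$, or \emph{stored} with $\mf m'(p)\equiv\xi_v$, with factor $1$.
\item A prime $p\mid k'$ outside $\mf m$ is \emph{fresh}, with factor $p^{-1/2}$.
\item A prime $p\mid k'$ in $\mf m$ is \emph{recalled} and leaves the memory, with factor $1_{\mf m(p)\equiv\xi_{v'}}-1/p$.
\end{itemize}
The rest of the memory is unchanged.
\begin{lem}\label{NORM}
The $\ell^2$ operator norm of $\mathsf M$ is $O(1/Q)$.
\end{lem}
\begin{proof}
Write $\mathsf M=\mathsf M_0+\mathsf M_1+\mathsf M_2$. Here $\mathsf M_1$ contains the transitions with a recall, $\mathsf M_2$ those with a store but no recall, and $\mathsf M_0$ the rest.

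\emph{The norm of $\mathsf M_0$.} This operator preserves the memory. For $D\in\mc S_J$ consider
\begin{equation}\label{FORM}
\frac1K\sum_{(k,k')=1}\ \sum_{D\mid[v,v']}\Phi(v,k)\ov{\Psi(v',k')}\,\kappa\Big(\frac{[v,v']}D-h(k-k')\Big),
\end{equation}
where $\Phi,\Psi$ are supported on pairs with $k\in(K,2K]$ and $(v,Dk)$ good. Each state occurs for $\Delta$ values of $D$, so it suffices to bound \eqref{FORM} by $O(\|\Phi\|_2\|\Psi\|_2/Q)$. By \eqref{DET} and Schur's test, the terms with $(k,k')>1$ would have norm $O(Q^2/P_0)$, so we may include them.

Split the positions by $\xi_v\bmod D$, and by intervals of length $DK_1/B^2$ for $\xi_v$. Only equal or adjacent intervals in the same class interact. We may therefore restrict to one class and two adjacent intervals, containing a position $w$ that satisfies (G1) for $D$.

Choose $w^*\in\mathbb Z^2$ with $[w,w^*]=1$, and represent $\theta_w$ by $w_2^*/w_2$. Every position in question is $jw+tDw^*$ with integers $j,t$ satisfying
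\[
|t|\le8K_1,\qquad|j+tD\theta_w|\le2.
\]
This parallelogram has area $\asymp K$, and by (G1) its first minimum is $\gg Q/K$. By Minkowski's second theorem, in a reduced basis its points have coordinates $|n_i|\le N_i$, with $N_1N_2\asymp K$ and $N_1,N_2\gg Q$. In these coordinates $[v,v']/D=\pm(n_1n_2'-n_2n_1')$.

Hence $E_\vartheta:=(e(\vartheta[v,v']/D))_{v,v'}$ is a submatrix of a tensor product of two matrices $(e(\pm\vartheta n_1n_2))$. Choose a reduced fraction $j/q$ with $q\le K/Q$ and $|\vartheta-j/q|\le Q/(qK)$. By the large sieve, each of the two factors has squared norm $\ll(1+N_1/q)(N_2+q)$. Thus $\|E_\vartheta\|\ll K/Q$ if $q>Q$, while $\|E_\vartheta\|\ll K$ always. The Fourier transform of $\kappa$ is
\[
\hat\kappa(\vartheta)=1-\sum_\rho\Big(\frac{\sin\pi Y(\vartheta-\rho)}{Y\sin\pi(\vartheta-\rho)}\Big)^2.
\]
It is $O(1)$ always, and $O(1/Q)$ if $q\le Q$. So $|\hat\kappa(\vartheta)|\,\|E_\vartheta\|\ll K/Q$ for all $\vartheta$. Inserting $\kappa(t)=\int_0^1\hat\kappa(\vartheta)e(\vartheta t)d\vartheta$ in \eqref{FORM}, and applying Cauchy--Schwarz and Parseval in $k$ and $k'$, gives the required bound.

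\emph{A counting estimate.} Fix a good state $s=(v,S)$ and a memory $\mf m$. Say that $p\mid k'$ \emph{matches} if $p\in\mf m$ and $\mf m(p)\equiv\xi_{v'}$. Consider
\[
\mc R(s,\mf m):=\sum_{s'}|\mathsf A(s,s')|\prod_{p\mid k',\ p\text{ not matching}}\frac1p.
\]
By \eqref{DET}, the terms with no match total $O(Q^2)$. Those among them in which $k'$ has a prime factor in $\mf m$ total $O(Q^2R/P_0)$. We claim that the terms with a match total $O(R/\Delta)$.

Let $p\in\mc B_i$ be the largest matching prime; there are $O(R)$ choices for it. Write $k'=\ell pu$ with $\ell\in\mc L_i$ and $u\in\mc U_i$. The product in $\mc R$ is at most $1/u$, and $\sum_{u\in\mc U_i}1/u\ll1$. We use $|\kappa(t)|\le1_{t=0}+Q^2/Y$.

Consider first the term $Q^2/Y$. Given $D$, the possible $\xi_{v'}$ are congruent modulo $Dp$, so they are $Dp/(4B^2)$-separated. They lie within $DK_1/B^2$ of $\xi_v$, so there are $O(K/p)$ of them. The contribution for each $p$ is $O(Q^4P_i^{1/50-1})$.

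In the term $1_{t=0}$ we have $[v,v']=h(S-D\ell pu)$, so for given $p$ and $u$ the pair $(D,\ell)$ determines $v'$. Reducing modulo $p$ gives
\[
v_2v_2'(\xi_v-\mf m(p))\equiv hS\not\equiv0\pmod p,
\]
which fixes $v_2'$ modulo $p$. Suppose two distinct pairs $(D,\ell)$ and $(\tilde D,\tilde\ell)$ occur, with positions $v'$ and $v''$. Then $D\ell\ne\tilde D\tilde\ell$, because $\ell\tilde\ell$ is coprime to $S$. Also $v_2'-v_2''=pj$ with $|j|\le B/p$. By \eqref{DET},
\[
j\equiv\ov{v_1}hu(\tilde D\tilde\ell-D\ell)\pmod{v_2},
\]
so $u$ is exceptional. The non-exceptional $u$ thus contribute $O(1/\Delta)$. By (G2), the others contribute $O(P_i^{1/50-1/2})$. Since $\Delta=L^{O(1)}$, the claim follows.

\emph{The norms of $\mathsf M_1$ and $\mathsf M_2$.} Apply Schur's test with the weight $\prod p^{-1/2}$, taken over the primes of $S$ and of $\mf m$.

In a weighted row sum, dropped and stored primes have factor $1$, matching primes have factor at most $1$, and the other primes of $k'$ have factor $1/p$. So the row sum is at most $2^r$ times the corresponding part of $\mc R(s,\mf m)$. It is $O(R/\Delta)$ for $\mathsf M_1$ and $O(Q^2)$ for $\mathsf M_2$.

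In a weighted column sum, a fresh prime has factor $1$, and a recalled prime has factor at most $2$ after summing over its old residue. A dropped prime has factor $1/p$. A stored prime has factor $1$, and is a match in $\mc R(s',\mf m')$. So the column sum is at most $3^r$ times the corresponding part of $\mc R(s',\mf m')$. It is $O(Q^2)$ for $\mathsf M_1$ and $O(R/\Delta)$ for $\mathsf M_2$. Both norms are therefore $\ll(Q^2R/\Delta)^{1/2}\ll1/Q$.
\end{proof}
\begin{proof}[Proof of Proposition \ref{MINOR}]
Let $\mathsf T$ be the restriction of $\mathsf A$ to the states with $S\mid v_1$. On these put $\Phi(v,S):=S^{-1/2}\ov{\gamma_{v_1/S}}\psi_{v_2}$. Let $\mf s_j:=\sum_{D\in\mc S_j}1/D$, so that $\Delta\mf s_{J+1}\ll\mf s_J$ and $\|\Phi\|_2^2\ll\mf s_{J+1}X$. Taking $v=(Dkc,b')$ and $v'=(Dk'c',b)$, we find
\begin{equation}\label{REP}
2K\Delta\la\mathsf T\Phi,\Phi\ra=\sum_{D\in\mc S_J}\frac{\Sigma_D}D,
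\end{equation}
where $\Sigma_D$ is the part of $\Sigma$ in which $(v,Dk)$ and $(v',Dk')$ are both good states.

\emph{The omitted terms.} Give each term of $\Sigma$ the mass $\nu(c)|\kappa(\cdot)|$. Fix $k,k',b'$, the value $t=kbc-k'b'c'$, and the class of $c$ modulo $b'$. If this class is non-zero, it determines $b$, and then $c\bmod k'$. By \eqref{NU}, a proportion $\eta$ of the non-zero classes therefore carries total mass $O(\eta Q^2XK)$. The zero class forces $t=0$, so that $|\kappa|\le Q^2/Y$. After summing over $b$ it carries mass $O(Q^4X)$. The same bounds hold with $\nu(c')$ in place of $\nu(c)$.

Moreover, the $D$ not coprime to a given $kk'$ carry a proportion $O(J/P_0)$ of $\mf s_J$. Cauchy--Schwarz and Lemma \ref{GOOD} now give
\[
\mf s_J^{-1}\sum_{D\in\mc S_J}|\Sigma-\Sigma_D|/D\ll XKP_0^{-1/9}.
\]
By \eqref{REP}, it remains to show that $\la\mathsf T\Phi,\Phi\ra\ll\mf s_{J+1}X/Q$.

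\emph{The moment bound.} Let $S_0$ be the largest element of $\mc S_{J+1}$, so that $\log S_0=o(R)$. States joined by a path of length $R$ have $|[v,v']|\ll RS_0$. By \eqref{DET}, each state is so joined to $O(RS_0^2)$ others, which is at most $e^R$. Since $\mathsf T^{2R}(s,s)=\sum_{s'}|\mathsf T^R(s',s)|^2\ge0$, Cauchy--Schwarz gives
\begin{equation}\label{MOM}
\|\mathsf T^R\Phi\|_2^2\le e^R\sum_{S,b}\frac1S\sum_{b\nmid c}\nu(c)\,\mathsf T^{2R}(s,s),\qquad s=((Sc,b),S).
\end{equation}

Fix $S$, $b$ and the class of $c$ modulo $b$. Shear $s$ to the state $s_0$ whose first coordinate lies in $(0,b)$. Then $\mathsf T^{2R}(s,s)$ is the sum of the $\mathsf A$-weights of those closed paths $(\xi_j,S^{(j)})_{0\le j\le2R}$ from $s_0$ for which
\[
\xi_j-\xi_0+Sc/b\equiv0\pmod{S^{(j)}}\quad\text{for all }j.
\]
Call a path \emph{consistent} if, for each $p$, the $\xi_j$ with $p\mid S^{(j)}$ agree modulo $p$. The congruences are soluble only for consistent paths. They then place $c$ in one class modulo $d:=\operatorname{lcm}_j(S^{(j)})/S$.

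As $R\log K\ll L^{1-\e}$, both $bd$ and the total number of paths are $x^{o(1)}$. By \eqref{NU}, the sum over our class of $c$ is therefore
\begin{equation}\label{PATHS}
\frac Nb\sum_{\text{consistent paths}}\frac{\text{weight}}d+O(x^{1-\delta+o(1)}).
\end{equation}

The sum in \eqref{PATHS} is the diagonal entry of $\mathsf M^{2R}$ at $(s_0,\emptyset)$. To see this, fix a closed path and a prime $p$. On a run of consecutive indices with $p\mid S^{(j)}$, the residue of $\xi_j$ modulo $p$ is constant. Between two runs, with residues $\xi$ and $\xi'$, the prime is either dropped and then fresh, or stored and then recalled. These two options total
\[
1/p+(1_{\xi\equiv\xi'}-1/p)=1_{\xi\equiv\xi'}.
\]
If $p\nmid S$, its first entry and last exit supply the remaining factor $1/p$.

Both $\mf s_{J+1}$ and $Q^{-2R}$ are at least $x^{-o(1)}$, so the error in \eqref{PATHS} is harmless. Lemma \ref{NORM} and \eqref{MOM} give $\|\mathsf T^R\Phi\|_2^2\le\mf s_{J+1}X\,O(1/Q)^{2R}$. H\"older's inequality for the spectral measure of $\Phi$ then yields
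\[
|\la\mathsf T\Phi,\Phi\ra|\le\|\Phi\|_2^{2-1/R}\|\mathsf T^R\Phi\|_2^{1/R}\ll\mf s_{J+1}X/Q.\qedhere
\]
\end{proof}

\section{A Comparison Theorem for Correlations}
Keep $\alpha$ and $\psi$ as in Section 3. Let $\operatorname{Spec}\alpha$ be the set of $|t|\le xQ^{10}$ such that, for some $q\le Q$ and some $k_0$,
\[
\Big|\sum_{k\equiv k_0\,(q)}\alpha_kk^{-1/2-it}\Big|>Q^{-4}K^{1/2}.
\]
As in \cite{MR}, raise this polynomial to the power $j:=\lceil2L/\log K\rceil$. An integer is a product of $j$ elements of $\mc S_1$ in at most $(jr)!$ ways. The discrete mean value theorem then shows that $\operatorname{Spec}\alpha$ is covered by
\begin{equation}\label{SPEC}
L^{O(1)}(2Q^8)^j(jr)!\le\exp(O(L^{1-\e}\LL))
\end{equation}
unit intervals.
\begin{prop}\label{TYPEII}
Let $F=\alpha*\phi$ and $G=\psi*\gamma$, where $\phi$ and $\gamma$ are $1$-bounded and supported on $m\asymp X/K$ and $c\asymp X/B$. If $\mc T_0\supset\operatorname{Spec}\alpha$, then
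\[
\la F,U^hG\ra=\la F,U^h\Pi G\ra+O(XQ^{-1/2}).
\]
\end{prop}
\begin{proof}
For primes $b\in(B,2B]$ put
\[
\Gamma_b(n):=\frac1{2\pi}\sum_\rho\int\varpi(t)b^{1/2-it}\hat\gamma(b\rho,t)e(\rho n)n^{-1/2+it}dt.
\]
Then $\Pi G=\sum_b\psi_b\Gamma_b/b$. Since $\rho\mapsto b\rho$ is a permutation, $\Gamma_b(bc)=\Pi\gamma(c)$. By Lemma \ref{HM} b), the coefficients of $\Gamma_b$ have squared norm $O(X)$. With $\gamma^\flat:=\gamma-\Pi\gamma$ we obtain
\[
U^h(G-\Pi G)=H+U^h\Xi,\qquad H:=U^h(\psi*\gamma^\flat),\qquad\Xi(n):=\sum_b\psi_b\Big(1_{b\mid n}-\frac1b\Big)\Gamma_b(n).
\]

\emph{The contribution of $\Xi$.} Apply Cauchy--Schwarz in $m$ to $\la F,U^h\Xi\ra$, and expand the square. We meet the sums
\[
\sum_{m\asymp X/K}\Big(1_{b\mid km+h}-\frac1b\Big)\Big(1_{b'\mid k'm+h}-\frac1{b'}\Big)\ov{\Gamma_b(km+h)}\Gamma_{b'}(k'm+h).
\]
For $t\in\mc T$ the factor $(1+h/km)^{it}$ has variation $L^{O(1)}$. So by \eqref{E} we may replace the product of the two brackets by its mean modulo $bb'$, with error $O(x^{1-\delta})$. That mean is $0$ if $b\ne b'$, is $-1/b^2$ if $b=b'$ and $k\ne k'$, and is at most $1/b$ otherwise. By Lemma \ref{HM} a), $\sum_m|\Gamma_b(km+h)|^2\ll X/K$. Hence $\la F,U^h\Xi\ra\ll XK^{-1/2}$.

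In the same way, \eqref{E} gives $\la U^h\Xi,\mathbf e\ra\ll X^{1/2}x^{-\delta}$ for $\mathbf e$ as in Lemma \ref{PI} b). That lemma also gives $\la U^h(G-\Pi G),\mathbf e\ra\ll X^{1/2}x^{-\delta/2}$. Taking $W(n/X)=1$ on the support of $H$, we conclude that
\begin{equation}\label{VANISH}
\hat H(\rho,t)\ll X^{1/2}x^{-\delta/2}\qquad(t\in\mc T_0).
\end{equation}

\emph{The contribution of $H$.} Let $\nu:=2+2|\Pi\gamma|^2$ on an interval $c\asymp X/B$ containing the support of $\gamma^\flat$. Then $|\gamma^\flat|^2\le\nu$, and \eqref{NU} holds by Lemma \ref{HM}. As $|H(n)|^2\le L\sum_{bc=n+h}\nu(c)$, we have $\|H\|_2^2\ll LX$ and $\sum_m|H(km)|^2\ll LX/K$. By Cauchy--Schwarz,
\[
|\la F,H\ra|^2\ll\frac XK\sum_{k,k'}\alpha_k\ov{\alpha_{k'}}\sum_mH(k'm)\ov{H(km)},
\]
and we must show that the multiple sum is $O(XK/Q)$.

The $O(K^2/P_0)$ pairs with $(k,k')>1$ are negligible. For the others, the inner sum is
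\[
\sum_{n,n'}H(n)\ov{H(n')}\,(\kappa+\kappa_0)(kn-k'n').
\]
Proposition \ref{MINOR}, applied to $\gamma^\flat$, handles $\kappa$. In the $\kappa_0$ part, each pair $k,k'$ contributes $O(Q^4LX/K)$, so we may restore the non-coprime pairs. What remains is
\[
\mc E:=\sum_\rho\int\Big|\frac1Y\sum_{z<n\le z+Y}(\alpha*H)(n)e(\rho n)\Big|^2dz.
\]

If $c\in L^2(\mathbb R)$ has norm $1$, then $\xi\mapsto Y^{-1}\int_{\xi-Y}^\xi c$ has norm at most $1$, and its derivative has norm at most $2/Y$. After a smooth cutoff to $\xi\asymp XK$, it therefore equals $\int c_1(t)\xi^{-1/2-it}dt$ with $\int|c_1|^2(1+t^2/T^2)dt\ll1$, where $T:=XQ^2$. By duality, with $q$ the denominator of $\rho$,
\[
\mc E\ll\sum_\rho\int\Big|\sum_{k_0\bmod q}\hat H(-k_0\rho,t)\sum_{k\equiv k_0\,(q)}\alpha_kk^{-1/2-it}\Big|^2\frac{dt}{1+t^2/T^2}.
\]
The mean value theorem gives $\int_{|t|\le T'}|\hat H|^2dt\ll(T'+X)L$. Hence the range $|t|>xQ^{10}$ contributes $O(XKL/Q^2)$, and so does the rest of the complement of $\operatorname{Spec}\alpha$. By \eqref{SPEC} and \eqref{VANISH}, the set $\operatorname{Spec}\alpha$ contributes $O(XKx^{-\delta/2})$.
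\end{proof}
\begin{thm}\label{COMP}
Let each of $F,G$ be the restriction to $I$ of a linear combination, with bounded coefficients, of two $1$-bounded multiplicative functions. There is a choice of $\mc T_0$ for which
\[
\la F,U^aG\ra=\la F,U^a\Pi G\ra+O(XL^{-1+7\e})\ll X\big(\|F\|_*\|G\|_*+L^{-1+7\e}\big).
\]
\end{thm}
\begin{proof}
We take $\mc T_0$ to be the union of $\operatorname{Spec}\alpha$ over the $L^{O(1)}$ sequences $\alpha$ constructed below. This is admissible by \eqref{SPEC}. By linearity and Lemma \ref{PI}, it suffices to prove the first equality for $F=f1_I$ and $G=g1_I$ with $f,g$ multiplicative.

A band is \emph{occupied} by $n$ if it contains a prime factor of $n$. The \emph{type} of $n$ records the first $r$ occupied bands (all of them, if there are fewer) and the last one. There are $O(\LL^{r+1})$ types. Restrict $F$ and $G$ to one type each, and let $j$ and $j'$ be the indices of their $r$th occupied bands, or $\infty$ if there is none. By Lemma \ref{PI} we may exchange $F$ and $G$ on replacing $a$ by $-a$. So assume $j\le j'$.

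Suppose $j$ is not the index of a low band. Then each type avoids all the low bands apart from fewer than $r$ specified ones. By \eqref{DENS} and the sieve, $\la F,U^hG\ra\ll XL^{-1+6\e}$. By Lemma \ref{HM} b), $\|F\|_*$ and $\|G\|_*$ are $O(L^{-1/2+3\e})$. So both sides are acceptable.

Suppose next that the type of $G$ occupies no band beyond the $j$th. Then it avoids all but at most $r$ specified bands. Hence $X^{-1}\sum|G(n)|$ and $\|G\|_*$ are $O(L^{-1+3\e})$, and again both sides are acceptable.

In the remaining case, the first $r$ occupied bands $\mc B_1,\dots,\mc B_r$ of the type of $F$ are low, and the last occupied band of the type of $G$ is later than them. Let $\omega_{\mc B_i}(m)$ count the primes of $\mc B_i$ dividing $m$. For $k\in\mc S_1$ the type of $km$ does not depend on $k$. Put $\phi(m):=f(m)\prod_i(1+\omega_{\mc B_i}(m))^{-1}$ if this is the type of $F$, and $\phi(m):=0$ otherwise. Unless the square of a band prime divides $n$, we have
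\[
F(n)=1_I(n)\sum_{km=n,\ k\in\mc S_1}f(k)\phi(m).
\]
For every $n$, the sum of the absolute values of the terms is at most $1$.

Split $k$ into $O(L^5)$ intervals $(K,K(1+L^{-4})]$, and replace the condition $km\in I$ by $Km\in I$. This writes $F$ as a sum of $O(L^5)$ convolutions as in Proposition \ref{TYPEII}, plus a bounded function supported on $O(XL^{-4})$ integers. Decompose $G$ in the same way, using one prime $b$ from its last occupied band. The remainders contribute $O(XL^{-2})$ to both sides. Proposition \ref{TYPEII} compares the rest with total error $O(L^{10}XQ^{-1/2})$.
\end{proof}

\section{Multiplicative Functions on the Major Arcs}
All estimates in this section are uniform in $\mc T_0$. Let $xe^{-2\LL^3}\le X'\le x$ and $V:=\prod_{p\le Q}(1-1/p)$. For $u$ supported on the $Q$-rough integers of $(X',2X']$, put
\[
\mc N(u)^2:=\frac1{X'}\sum_\chi\int_{\mc T}|\hat u(\chi,t)|^2dt.
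\]
By Lemma \ref{HM}, changing $u$ by $O(1)$ at $O(X'L^{-4})$ integers changes $\mc N(u)$ by $O(L^{-2})$. We call such changes negligible.
\begin{lem}\label{ROUGH}
Let $F$ be bounded and supported on $I$. For $Q$-smooth $s$, let $F_s$ be the restriction of $n\mapsto F(sn)$ to $Q$-rough $n$, and take $X'=X/s$. Then
\[
\|F\|_*\ll\LL\max_{s\le\exp(\LL^3)}\mc N(F_s)+L^{-2}.
\]
\end{lem}
\begin{proof}
By Rankin's bound we may discard the larger $s$. For $Q$-rough $n$ we can write $\sum_\rho c_\rho e(-\rho sn)=\sum_\chi c_{s,\chi}\ov\chi(n)$. The integers with $Q$-smooth part $s$ have density $V/s$, so Parseval's identity gives $\sum_\rho|c_\rho|^2=V\sum_{s,\chi}|c_{s,\chi}|^2/s$. By duality,
\[
\sum_\rho|\hat F(\rho,t)|^2\le V^{-1}\sum_{s,\chi}|\hat F_s(\chi,t)|^2.
\]
Integrate, and use $\sum_s1/s=V^{-1}\ll\LL$.
\end{proof}
Let $M_1(f)\ge M(f)$ be the minimum defining $M(f)$ restricted to $|t|\le xL^{260}$. Given $(\chi_0,t_0)$, let $f^\circ$ be the multiplicative function equal to $f$ on $Q$-smooth integers and to $\chi_0(n)n^{it_0}$ on $Q$-rough ones. The next proof follows the triple product approach to Hal\'asz's theorem in \cite{GHS}.
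\begin{lem}\label{HALNORM}
Let $f$ be $1$-bounded and multiplicative.

a) We have $\|f1_I\|_*\ll\LL^{O(1)}(e^{-M_1(f)}+1/L)$.

b) Suppose that $M_1(f)\le\LL^{1/2}$, attained at $(\chi_0,t_0)$. Then $\|(f-m_ff^\circ)1_I\|_*\ll L^{-1/12}$ for a number $m_f\ll1$ that satisfies
\[
m_f\ll\exp\big(-(1-\e)(M(f)-\D(f,\chi_0n^{it_0};Q)^2)\big).
\]
\end{lem}
\begin{proof}
a) By Lemma \ref{ROUGH} it suffices to bound $\mc N(u)$, where $u(n):=f(n)W(n/X')$ on $Q$-rough $n$. Here $W$ is the trapezoid on $[1,2]$ with sloping sides of width $L^{-4}$. Write $\xi^{1/2}W(\xi)=\int\tilde W(\tau)\xi^{-i\tau}d\tau$. Then $\tilde W,\tilde W'\ll1/(1+|\tau|)$ and $\tilde W\ll L^4/\tau^2$.

The $Z$-rough $n$ contribute $O(\LL/\log Z)$, by Lemma \ref{HM} b). Every other $n$ is uniquely $n_1n_2n_3$ for one of $O(\LL)$ values $y=Z^{2^{-j}}\ge Q^{1/2}$, $j\ge1$, where $n_1$ is $Z$-rough, $n_2>1$ is composed of primes in $(y,y^2]$, and $n_3$ is $y$-smooth. By Rankin's bound, the restriction $xe^{-2\LL^3}y^{-\LL^2}\le n_1\le2x$ is a negligible change.

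Let $R_i(\chi,t):=\sum f(n_i)\ov\chi(n_i)n_i^{-1-it}$, summed over the $Q$-rough $n_i$ just described. The contribution of $y$ to $X'^{-1/2}\hat u(\chi,t)$ is
\begin{equation}\label{PERRON}
\int\tilde W(\tau)X'^{i\tau}(R_1R_2R_3)(\chi,t+\tau)\,d\tau.
\end{equation}
We truncate this at $|\tau|\le x$, with error $L^{O(1)}/x$.

For every thin set $\mc T'$, Lemma \ref{HM} b) and the sieve give
\[
\sum_\chi\int_{\mc T'}|R_1|^2dt\ll\frac{\LL}{\log Z}\sum\frac1{n_1}\ll\LL^{O(1)}\frac{\log y}{L^2}.
\]
The sieve also gives $\sum_{\xi<n_2\le e\xi}1/n_2\ll1/\log y$, and $\sum1/n_2\ll1$. So by Gallagher's lemma, $\int|R_2|^2dt\ll1/\log y$ over any unit interval.

Finally, let $\mc F(s)$ be the Euler product of $f\ov\chi$ over $Q<p\le x$. Then $|R_3(\chi,t)|\asymp|\mc F(1+1/\log y+it)|$. Express the latter as a Poisson integral over $\operatorname{Re}s=1$. The points further than $L$ from $t$ contribute $O(1)$, so $R_3\ll1+\LL Le^{-M_1(f)}$. Cauchy--Schwarz in \eqref{PERRON}, with weight $|\tilde W|$, now proves a).

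b) Let $\mc W$ be the set of $(\chi,t)$ with $\chi=\chi_0$ and $|t-t_0|\le L^{-1/2}$. If $(\chi,t)\notin\mc W$, $|t|\le x^2$ and $\log y\ge L^{9/10}$, then \eqref{VK} gives $\D(\chi n^{it},\chi_0n^{it_0};y)^2\ge\LL/5-O(1)$. By the triangle inequality,
\begin{equation}\label{REPEL}
\D(f,\chi n^{it};y)^2\ge\LL/6.
\end{equation}
Hence $R_3\ll L^{9/10}$ off $\mc W$; for smaller $y$ this bound is trivial. By the estimates in a), the part of \eqref{PERRON} with $(\chi,t+\tau)\notin\mc W$ is $O(L^{-1/11})$, both pointwise and in $L^2$ over $(\chi,t)$.

Those estimates also give $\int_{\mc W}|R_1R_2R_3|\ll\LL^{O(1)}$. In the remaining part we may therefore replace $\tilde W(\tau)X'^{i\tau}$ by $\tilde W(t_0-t)X'^{i(t_0-t)}x^{i(t+\tau-t_0)}$, with error $O(L^{-1/3}/(1+|t-t_0|))$. Thus, in both senses,
\begin{equation}\label{MAIN}
X'^{-1/2}\hat u(\chi,t)=2\pi Vm_f1_{\chi=\chi_0}\tilde W(t_0-t)X'^{i(t_0-t)}+O(\LL L^{-1/11}),
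\end{equation}
where $m_f\ll\LL^{O(1)}$ is independent of $X'$ and $\mc T$.

The same holds for $\chi_0(n)n^{it_0}$ in place of $f$. Evaluating at $(\chi_0,t_0)$ by the fundamental lemma shows that the constant may then be taken to be $1$. Subtracting and applying Lemma \ref{ROUGH} proves the first claim.

Let $f'$ be the multiplicative function equal to $1$ on $Q$-smooth integers and to $f(n)\ov{\chi_0}(n)n^{-it_0}$ on $Q$-rough ones. Evaluate \eqref{MAIN} at $(\chi_0,t_0)$ with $X'=x/2s$, and sum over $Q$-smooth $s\le\exp(\LL^3)$ with weight $1/s$. This shows that $m_f$ is, up to $O(L^{-1/12})$, the mean of $f'$ with weight $(2n/x)^{-1/2}W(2n/x)$. By \eqref{H}, $m_f\ll(1+M')e^{-M'}$, where $M'=\D(f',n^{i\tau};x)^2\le\LL^{1/2}$ for some $|\tau|\le L^2$.

The argument for \eqref{REPEL} forces $|\tau|\le L^{-1/2}$. Hence
\[
M'+\D(f,\chi_0n^{it_0};Q)^2\ge\D(f,\chi_0n^{i(t_0+\tau)};x)^2-O(1)\ge M(f)-O(1),
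\]
which gives the bounds on $m_f$.
\end{proof}
The functions in Theorem \ref{CHOW} admit a much better approximation.
\begin{lem}\label{REG}
Let $f$ be $1$-bounded and multiplicative. Suppose $f(p)=\varphi(p)$ for $p>Z$, where $\varphi$ is a $1$-bounded step function with at most one jump. Define $f^\circ$ using $(\chi_0,t_0)=(1,0)$. There is $|m_f|\le1$, independent of $X$, such that
\[
\|(f-m_ff^\circ)1_I\|_*+\Big|\frac1x\sum_{n\le x}(f-m_ff^\circ)(n)\Big|\ll\LL^{O(1)}/L.
\]
\end{lem}
\begin{proof}
All but $O_A(X'L^{-A})$ integers $n\le2X'$ have the form $pm$ with $p>\max\{Z,P^+(m)\}$, where $P^+$ denotes the largest prime factor. By the prime number theorem, the sum of $f$ over the $Q$-rough integers of an interval $I'\subset(X',2X']$ is therefore $\int_{I'}\varrho_f+O_A(X'L^{-A})$, where
\[
\varrho_f(\xi):=\sum_{\substack{m\ Q\text{-rough}\\ m\max\{Z,P^+(m)\}<\xi}}\frac{f(m)\varphi(\xi/m)}{m\log(\xi/m)}.
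\]
Let $\xi$ vary over $|\log(\xi/x)|\le2\LL^3$. The $m$ for which the summation condition or $\varphi(\xi/m)$ changes have $\sum1/m\ll\LL^4$, as one sees by fixing $P^+(m)$ when it exceeds $Z$. For the others, $1/\log(\xi/m)$ changes by $O(\LL^3/\log^2Z)$. Thus $\varrho_f(\xi)=\varrho_f(x)+O(\LL^{O(1)}/L)$.

Put $m_f:=\varrho_f(x)/\varrho_1(x)$, so that $|m_f|\le1$. Let $u:=f-m_f$ on the $Q$-rough integers of $(X',2X']$. Then
\begin{equation}\label{SHORT}
\sum_{n\in I'}u(n)\ll_A|I'|\LL^{O(1)}/L+X'L^{-A}.
\end{equation}
Summing over $Q$-smooth parts and dyadic ranges bounds the second term in the lemma. For the first, it remains by Lemma \ref{ROUGH} to bound $\mc N(u)$.

Let $T_1:=L^{A_1}$ with $A_1$ a large constant. By \eqref{SHORT} and Gallagher's lemma, the range $\chi=1$, $|t|\le T_1$ contributes $O(\LL^{O(1)}/L)$. We show that the other $(\chi,t)$ contribute $O(L^{-2})$, for $f$ and for $1$ separately. The exponents $O(1)$ below do not depend on $A_1$.

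Write $n=pm$ as above. Split $p$ into intervals $(P,P']$ with $P'\le P(1+L^{-5})$ on which $\varphi$ is constant. Replace the conditions on $m$ by $P^+(m)\le P$ and $Pm\in(X',2X']$, and the indicator of the primes by $\Lambda/\log P$. These changes alter $\mc N$ by $O(L^{-2})$. They leave $O(L^6)$ convolutions.

Suppose $P\le x^{3/4}$. By \eqref{VK}, the polynomial over $(P,P']$ is $O(P^{1/2}/T_1)$. Applying Lemma \ref{HM} b) to the polynomial in $m$, we see that the convolution contributes $O(1/T_1)$.

Suppose $P>x^{3/4}$. Bound the polynomial in $m$ trivially by $O((X'/P)^{1/2})$. It then suffices to bound the $L^2$ norm of the other by $O(P^{1/2}L^{-8})$. Use Vaughan's identity with $U:=x^{1/5}$:
\[
\Lambda_{>U}=\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1+\Lambda_{>U}*(\mu_{>U}*1).
\]
The first two terms have a smooth variable of size at least $x^{1/3}$. By \eqref{E} their polynomials are $\ll P^{1/2}L^{O(1)}(1_{\chi=1}/|t|+x^{-90\delta})$, which has $L^2$ norm $\ll P^{1/2}L^{O(1)}T_1^{-1/2}$.

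In the third term, split the argument of $\Lambda_{>U}$ into intervals of relative length $L^{-A_2}$ and separate the variables as before. For a large absolute $A_2$, Lemma \ref{HM} b) and divisor bounds show that this costs $O(P^{1/2}L^{-8})$. Each of the $L^{O(1)}$ pieces is $\ll P^{1/2}L^{O(1)}/T_1$, by \eqref{VK} and Lemma \ref{HM} b). Taking $A_1$ large completes the proof.
\end{proof}

\section{Proofs of the Main Theorems}
We discard $n\le2x/L$ and split the remaining range into dyadic intervals $I$. When applying Theorem \ref{COMP} we conjugate the second function, and at the end we rename $\e$.
\begin{proof}[Proof of Theorem \ref{CHOW}]
We begin with c). Replace first $f_1$ and then $f_2$ by $m_{f_j}f_j^\circ$. By Theorem \ref{COMP}, Lemma \ref{REG} and \eqref{K},
\begin{align}
\frac1x\sum_{n\le x}f_1(n)f_2(n+a)&=m_{f_1}m_{f_2}\prod_{p\le Q}\sigma_p(f_1,f_2)+O(L^{-1+7\e}),\notag\\
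\frac1x\sum_{n\le x}f_j(n)&=m_{f_j}\prod_{p\le Q}\sigma_p(f_j)+O(\LL^{O(1)}/L).\label{MEAN}
\end{align}
Here $|\sigma_p(f_j)|\ge(1-1/p)^2$. Also $\sigma_p(f_1,f_2)=\sigma_p(f_1)\sigma_p(f_2)+O(p^{-2})$ for $p\nmid a$. This proves c).

Part b) follows from c) and the Selberg--Delange formula \cite[Chapter II.5]{Ten}, which gives
\[
\frac1x\sum_{n\le x}\mu^2(n)z^{\omega(n)}=\frac{L^{z-1}}{\Gamma(z)}\prod_p\sigma_p(\mu^2z^\omega)\Big(1-\frac1p\Big)^{z-1}+O(1/L)\qquad(|z|\le1).
\]

In a), the local factor at $p\nmid a$ is $1-4/p+2/p^2\ne0$ if $p\le y$, and $1-2/p^2$ if $p>y$. It is positive at $p\mid a$. So the product has the stated size. If $y\le Z$, then a) follows from \eqref{K}, since the squares of primes above $Z$ are negligible.

If $y\ge Z$, then for $|t|\le L^2$ the classical lower bound for $\zeta$ gives
\[
\D(\mu_y,n^{it};x)^2\ge\log\log Z+\log|\zeta(1+1/\log Z+it)|-O(1)\ge\LL-O(\log\LL).
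\]
By \eqref{H}, the mean of $\mu_y$ is $O(\LL^{O(1)}/L)$. By c), both sides of a) are then $O(L^{-1+\e})$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{ARB}]
The last bound for the mean, together with \eqref{MEAN}, gives $m_{\mu_y}\ll\LL^{O(1)}/L$. So $\|\mu_y1_I\|_*\ll\LL^{O(1)}/L$ by Lemma \ref{REG}. Now apply Theorem \ref{COMP}.
\end{proof}
\begin{proof}[Proof of Theorem \ref{HAL}]
Suppose first that $M_1(f)+M_1(g)\ge\LL^{1/2}$. Then $\LL^{O(1)}\ll e^{\e(M_1(f)+M_1(g))}$, and the bound follows from Theorem \ref{COMP} and Lemma \ref{HALNORM} a).

Otherwise Lemma \ref{HALNORM} b) applies to $f$ and $g$, say with $(\chi_0,t_0)$ and $(\chi_1,t_1)$. By Theorem \ref{COMP}, the correlation on $I$ is $m_fm_g$ times that of $f^\circ$ and $g^\circ$, up to $O(XL^{-1/12})$. This error is acceptable.

The function $f^\circ(n)g^\circ(n+a)n^{-it_0}(n+a)^{-it_1}$ is a product over $p\le Q$ of $1$-bounded functions of $n\in\mathbb Z_p$. Let $\sigma_p'$ be their means (compare \cite{Klu}). The fundamental lemma and \eqref{E} give
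\[
\frac1X\Big|\sum_{n\in I}f^\circ(n)g^\circ(n+a)\Big|\le\prod_{p\le Q}|\sigma_p'|+O(1/L).
\]
If $p$ divides neither $a$ nor the conductors, then
\[
\sigma_p'=1+\big(f(p)\ov{\chi_0}(p)p^{-it_0}+g(p)\ov{\chi_1}(p)p^{-it_1}-2\big)/p+O(p^{-2}).
\]
If $p\nmid a$ divides a conductor, then up to $O(1/p)$ the factor $\sigma_p'$ is a normalized Jacobi sum containing a primitive character, so it is $O(p^{-1/2})$. Thus
\[
\prod_{p\le Q}|\sigma_p'|\ll\exp\big(-\D(f,\chi_0n^{it_0};Q)^2-\D(g,\chi_1n^{it_1};Q)^2\big).
\]
Multiplying by the bounds for $m_f$ and $m_g$ proves the inequality.

It remains to prove optimality. Take $f=g=\mu^2z^\omega$ with $\frac{1+\e}2<z<1$. Then $M(f)=(1-z)\LL+O(1)$, and by Theorem \ref{CHOW} b) the normalized correlation is $\asymp e^{-2M(f)}$. This dominates $L^{-1+\e}$, so the first term is sharp.

For the second term we adapt the construction of \cite[Proposition 4]{Hug}. Let $f,g$ be completely multiplicative, with independent uniform signs at the primes. For given $\chi$ and $t$, Hoeffding's inequality shows that $\operatorname{Re}\sum_{L^2<p\le x}f(p)\ov\chi(p)p^{-1-it}$ exceeds $1$ with probability at most $e^{-L^2/2}$. Take a union bound over $\chi$ and over $t\in L^{-1}\mathbb Z$. With probability $1-O(1/x)$, we get $e^{-M(f)}+e^{-M(g)}\ll\LL/L$.

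Now redefine $g(p):=f(p-a)$ for $\frac12(x+a)<p\le x+a$. This changes $M(g)$ by $O(1)$. Every term $f(n)g(n+a)$ with $n\le x$ has non-negative expectation, and $\gg x/L$ of these terms equal $1$ identically. So some choice of signs has $\sum_{n\le x}f(n)g(n+a)\gg x/L$ and $e^{-M(f)-M(g)}\ll\LL^2/L^2$, as required.
\end{proof}

\end{document}
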